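\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}{Problem}
\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}
\newcommand{\Cov}{\mathcal C}\newcommand{\U}{\mathcal U}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\setlist{topsep=3pt,itemsep=2pt,parsep=0pt}
\title{The Erd\H{o}s Matching Conjecture and its rainbow version\\
in an asymptotically optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
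\maketitle
\begin{abstract}
Let $\F_0,\ldots,\F_s$ be families of $k$-subsets of $\{1,\ldots,n\}$,
and suppose that one cannot choose pairwise disjoint sets, one from
each family. For $n\ge(k+1)(s+Cs^{24/25})$, where $C$ is an absolute
constant, we prove
\[
 \min_j|\F_j|\le\binom nk-\binom{n-s}k.
\]
Equality holds only when every family consists of the $k$-sets meeting
one fixed $s$-set. The bound fails for $n=k(s+1)-1$, so the range is
asymptotically optimal as $k$ and $s$ tend to infinity at arbitrary
relative rates. Thus the Erd\H{o}s Matching Conjecture, and its rainbow
version due to Aharoni and Howard and to Huang, Loh and Sudakov, hold
for $n\ge(1+o(1))ks$. The proof combines a stable tail inequality for
sums of independent variables, a rounding of fractional matchings
whose loss does not depend on $k$, and a random matching argument for
links.
\end{abstract}

{\small\noindent\textbf{Keywords:} Erd\H{o}s Matching Conjecture;
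rainbow matchings; cross-intersecting families; shifting.\par}

\section{Introduction}
Write $[n]=\{1,\ldots,n\}$, and write $\binom Vk$ for the collection of
$k$-subsets of a set $V$. A \emph{rainbow matching} of families
$\F_0,\ldots,\F_s$ is a choice of pairwise disjoint sets $F_j\in\F_j$,
$0\le j\le s$. Families without a rainbow matching are
\emph{cross-dependent}. Two families are cross-dependent exactly when
they are cross-intersecting. A family $\F$ of nonempty sets is
cross-dependent with $s$ further copies of itself exactly when its
matching number $\nu(\F)$ is at most $s$.

For two families, the extremal problem is solved as soon as two
disjoint $k$-sets exist.

\begin{theorem}[Erd\H{o}s--Ko--Rado~\cite{EKR}, Pyber~\cite{Pyber}]
If $n\ge2k$ and $\F_0,\F_1\subseteq\binom{[n]}k$ are
cross-intersecting, then $|\F_0||\F_1|\le\binom{n-1}{k-1}^2$.
\end{theorem}

Sharp thresholds are also known for cross $t$-intersecting pairs.
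Zhang and Wu~\cite{ZW} and Tanaka and Tokushige~\cite{TT} proved the
star product bound for $n\ge(t+1)(k-t+1)$. Wu and Zhang~\cite{WZ}
reached the same threshold for nontrivial pairs, where earlier results
required $n$ to be at least quadratic in $k$. We study the corresponding
question about thresholds when the number of families grows. The
product then favours unbalanced systems, such as two equal stars together with
$s-1$ complete families. The natural quantity is the size of the
smallest family.

There are two basic constructions. For an $s$-set $X\subseteq[n]$, the
\emph{cover family} and its size are
\[
 \Cov_k(X)=\{F\in\tbinom{[n]}k:F\cap X\ne\varnothing\},\qquad
 M(n,k,s)=\binom nk-\binom{n-s}k.
\]
The \emph{clique} consists of all $k$-subsets of $[k(s+1)-1]$. In either
case, $s+1$ copies of the family are cross-dependent. Erd\H{o}s
conjectured in 1965 that the better construction is optimal for a
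single family. The extension to distinct families is the rainbow
version of his conjecture.

\begin{conjecture}[Erd\H{o}s~\cite{Erdos}, Aharoni--Howard~\cite{AH},
Huang--Loh--Sudakov~\cite{HLS}]\label{conj}
If $n\ge k(s+1)$ and $\F_0,\ldots,\F_s\subseteq\binom{[n]}k$ are
cross-dependent, then
\[
 \min_j|\F_j|\le\max\Bigl\{M(n,k,s),\binom{k(s+1)-1}k\Bigr\}.
\]
\end{conjecture}

For a single family, Erd\H{o}s~\cite{Erdos} proved the cover bound for
large $n$. Bollob\'as, Daykin and Erd\H{o}s~\cite{BDE} obtained a
threshold of order $k^3s$, and Huang, Loh and Sudakov~\cite{HLS}
obtained one of order $k^2s$. The following thresholds have the
correct order.

\begin{theorem}[Frankl~\cite{F13}, Frankl--Kupavskii~\cite{FK}]
Let $\F\subseteq\binom{[n]}k$ and $\nu(\F)\le s$. Then
$|\F|\le M(n,k,s)$ if $n\ge(2s+1)k-s$. The same holds if
$n\ge\frac53sk-\frac23s$ and $s$ exceeds an absolute constant.
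\end{theorem}

For distinct families, the correct order was reached later.

\begin{theorem}[Keevash--Lifshitz--Long--Minzer~\cite{KLLM}]\label{thm:KLLM}
There is an absolute constant $C_0$ with the following property.
Let $n\ge C_0(s+1)k$, and let $\F_0,\ldots,\F_s\subseteq\binom{[n]}k$
be cross-dependent with $|\F_j|\ge M(n,k,s)$ for all $j$. Then
$\F_0=\cdots=\F_s=\Cov_k(X)$ for some $s$-set $X$.
\end{theorem}

Kupavskii~\cite{Kup} proved the rainbow bound for $n>3e(s+1)k$ and
$s>10^7$. Lu, Wang and Yu~\cite{LWY} proved it for $n\ge2k(s+1)$ when
$n$ is large in terms of $k$.

For fixed $k$, Alon, Frankl, Huang, R\"odl, Ruci\'nski and
Sudakov~\cite{AFHRRS} related matchings to tail bounds for sums of
independent nonnegative variables. Vlassis and Thomas~\cite{VT}
recently proved Gaffke's conjecture~\cite{Gaffke} on such variables.
Their theorem led to proofs of Feige's conjecture~\cite{Feige}; see
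\cite{Fu,NW}. Cao, Liu and Zhang~\cite{CLZ} then proved the
single-family cover bound, with stability, for $n\ge(k+1)s$ and
$s\ge s_0(k)$, and with a slightly smaller coefficient for $k\ge5$.
This is the closest earlier work. It concerns fixed uniformity, and
leaves the following question.

\begin{problem}\label{prob}
Does the cover bound hold for $n\ge(1+o(1))ks$ as $k,s\to\infty$, with no
relation between $k$ and $s$? Does it hold in this range for distinct families?
\end{problem}

We answer both parts affirmatively. The families may also have
different uniformities.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $k\ge2$, $s\ge1$ and
\[
 n\ge(k+1)\bigl(s+Cs^{24/25}\bigr).
\]
Let $\F_j\subseteq\binom{[n]}{k_j}$, $0\le j\le s$, be cross-dependent,
where $1\le k_j\le k$. If $|\F_j|\ge M(n,k_j,s)$ for all $j$, then there
is an $s$-set $X$ such that $\F_j=\Cov_{k_j}(X)$ for all $j$.
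\end{theorem}

In particular, Conjecture~\ref{conj} holds in this range, and every
$\F\subseteq\binom{[n]}k$ with $\nu(\F)\le s$ has at most $M(n,k,s)$
members. At $n=k(s+1)-1$ the complete family violates the cover bound.
Hence the least threshold beyond which that bound holds is
\[
 ks\,\bigl(1+O(k^{-1}+s^{-1/25})\bigr).
\]
Since $k$ may be arbitrarily large for a given $s$, the theorem also has a form for
the biased measure $\mu_p(\F)=\sum_{F\in\F}p^{|F|}(1-p)^{n-|F|}$.

\begin{corollary}\label{cor:measure}
If $0<p\le(s+Cs^{24/25})^{-1}$ and $\F_0,\ldots,\F_s\subseteq2^{[n]}$ are
cross-dependent, then $\min_j\mu_p(\F_j)\le1-(1-p)^s$.
\end{corollary}

This fails for $p>1/(s+1)$ and large $n$, as the sets of size greater
than $n/(s+1)$ show. We do not settle Conjecture~\ref{conj} in the
window between $k(s+1)$ and our threshold, which includes the range
where the clique is larger. For bounded $s$ we rely on
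Theorem~\ref{thm:KLLM}. For one family, fixed $k$ and large $s$, the range
in~\cite{CLZ} is slightly wider than ours.

The usual passage from fractional to integral matchings needs $s$ to
be large in terms of $k$. We avoid it by observing that representatives
of shifted families may overlap, provided that no initial interval is
overloaded. After a few irregular sets are discarded, only $s^2$
intervals have to be checked, whatever the value of $k$. Independent
sampling from fractional matchings then suffices. The sizes of these
fractional matchings come from a tail inequality in which every
nonintegral weight is penalized. Its proof starts from the
Vlassis--Thomas theorem and Gr\"unbaum's inequality, as
in~\cite{Fu,NW}, and its gain is independent of $k$.

This shows that the families are, on average, close to a cover. To
make the conclusion exact, we use Frankl's decomposition by traces on
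$[s+1]$~\cite{F13} and random matchings, as in~\cite{FK,Kup}. The
additional step is a dichotomy. Either a family contains a long
arithmetic progression and can be served from a small reserve of
vertices, or all its links are large enough for a greedy choice.

Section~\ref{sec:prelim} collects the facts on shifting, shadows and
random blocks. Section~\ref{sec:tail} proves the tail inequality.
Section~\ref{sec:fractional} treats families far from a cover, and
Section~\ref{sec:links} completes the shifted case.
Section~\ref{sec:equality} reverses the shifts and proves
Theorem~\ref{thm:main}. Appendix~\ref{sec:appendix} contains a proof of
the Vlassis--Thomas theorem, so no result of \cite{CLZ,Fu,NW,VT} is
used without proof.

\section{Preliminaries and structural reductions}\label{sec:prelim}

\subsection{Shifting and restriction}
For $u<v$, the shift $S_{uv}$ acts on the pairs $\{P+u,P+v\}$ with
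$u,v\notin P$. If a family contains only $P+v$ from such a pair, this
member is replaced by $P+u$. Nothing else changes. A family is
\emph{shifted} if no shift changes it. For sets of equal size, write
$A\preceq B$ if the $i$th smallest element of $A$ is at most that of $B$
for every $i$. A shifted family containing $B$ contains every
$A\preceq B$.

Simultaneous shifts preserve sizes and cross-dependence~\cite{HLS}.
Indeed, suppose that a rainbow matching of the new families uses a new
member $P+u$. Interchanging $u$ and $v$ in all its sets gives a rainbow
matching of the old families, because a member $Q+v$ with $u\notin Q$
survives the shift only if $Q+u$ was already present.

\begin{lemma}\label{lem:prefix}
Let $\F_0,\ldots,\F_s\subseteq\binom{[n]}k$ be shifted, and let
$A_j\in\F_j$. If $\sum_j|A_j\cap[v]|\le v$ for every $v\in[n]$, then the
families have a rainbow matching.
\end{lemma}
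\begin{proof}
List the elements of all the $A_j$, with multiplicity, in nondecreasing
order. By hypothesis, the $i$th entry is at least $i$. Replacing that
entry by $i$ turns the $A_j$ into disjoint sets $A_j'\preceq A_j$.
\end{proof}

We use the Kruskal--Katona theorem in Lov\'asz's form~\cite{Lovasz}: if
a family of $k$-sets has size $\binom xk$ with real $x\ge k$, then its
members contain at least $\binom x\ell$ sets of size $\ell$, for
$1\le\ell\le k$. The family obtained for $\ell=k-1$ is the
\emph{shadow}, denoted by $\partial$.

\begin{lemma}\label{lem:restriction}
Let $1\le\ell\le k<n-s$, and let $\F\subseteq\binom{[n]}\ell$ satisfy
$|\F|\ge M(n,\ell,s)$.
\begin{itemize}
\item[\rm(i)] At least $M(n,k,s)$ sets in $\binom{[n]}k$ contain a member
of $\F$.
\item[\rm(ii)] If $\ell=k\ge2$ and $\F$ is shifted, then
$|\F\cap\binom{[n-1]}k|\ge M(n-1,k,s)$.
\end{itemize}
\end{lemma}
\begin{proof}
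If more than $\binom{n-s}k$ of the $k$-sets contained no member, more
than $\binom{n-s}\ell$ of the $\ell$-sets would lie outside $\F$. This
proves (i). For (ii), put $\mathcal D=\binom{[n-1]}k\setminus\F$. By
shiftedness, $B+n\notin\F$ for every $B\in\partial\mathcal D$. If
$|\mathcal D|>\binom{n-1-s}k$, then $\F$ omits more than
$\binom{n-1-s}k+\binom{n-1-s}{k-1}=\binom{n-s}k$ sets, a contradiction.
\end{proof}

\subsection{Shadows and random blocks}
The next bound is due to Frankl~\cite{F91}. We include the short proof.

\begin{lemma}\label{lem:shadow}
Let $m\ge2$ and $N\ge km$. If $\mathcal H\subseteq\binom{[N]}k$ is
shifted and $\{m,2m,\ldots,km\}\notin\mathcal H$, then
$|\mathcal H|\le(m-1)|\partial\mathcal H|$.
\end{lemma}
\begin{proof}
For $A\in\mathcal H$, shiftedness gives an $i\in[k]$ with
$|A\cap[im-1]|\ge i$. Choose the largest such $i$. Then
$|A\cap[im-1]|=i$. Let $A$ send weight $1/i$ to each of the sets
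$B=A-x$ with $x\in A\cap[im-1]$. The index $i$ is determined by $B$: it
is the largest $i'\in[k]$ with $|B\cap[i'm-1]|\ge i'-1$. Thus $B$
receives weight from at most $(im-1)-(i-1)=i(m-1)$ members, and its
total weight is at most $m-1$.
\end{proof}

Let $X$ be a sum of independent or negatively associated variables
with values in $[0,1]$, and let $0<\xi\le1$. The Chernoff bounds
(see~\cite{DR}) are
\begin{align}
 \PP(X\ge(1+\xi)\mu)&\le e^{-\xi^2\mu/3}\qquad\text{if }\EE X\le\mu,
 \label{eq:upper}\\
 \PP(X\le(1-\xi)\mu)&\le e^{-\xi^2\mu/2}\qquad\text{if }\EE X\ge\mu.
 \label{eq:lower}
\end{align}
The coordinates of a uniformly random permutation are negatively
associated, and so are nonincreasing functions of disjoint sets of
these coordinates~\cite{JP}. In particular, both bounds apply to
hypergeometric variables.

By \emph{random blocks} in an ordered set $V$ we mean consecutive
segments of length $k-1$ in a uniformly random ordering of $V$.

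\begin{lemma}\label{lem:blocks}
Let $\G\subseteq\binom V{k-1}$ be shifted and have density $a$. The
number of members of $\G$ among a given collection of random blocks
satisfies~\eqref{eq:lower}. Any $q$ given blocks all lie outside $\G$
with probability at most $(1-a)^q$.
\end{lemma}
\begin{proof}
A block belongs to $\G$ exactly when its sorted tuple of elements is
coordinatewise at most that of some member. The indicator of this
condition is a nonincreasing function of the tuple. Hence the indicators
for the different blocks are negatively associated.
\end{proof}

\section{A stable tail inequality}\label{sec:tail}

Let $E_0,\ldots,E_k$ be independent exponential variables of mean one.
For $y\in[-1,\infty)^k$, put
\[
 K(y)=\PP\Bigl(\sum_{i=1}^ky_iE_i\le E_0\Bigr).
\]

\begin{theorem}[Vlassis--Thomas~\cite{VT}]\label{thm:VT}
Let $Y_1,\ldots,Y_k$ be independent variables of mean zero, each taking
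finitely many values in $[-1,\infty)$. Then
$\PP(K(Y_1,\ldots,Y_k)\le\alpha)\le\alpha$ for $0\le\alpha\le1$.
\end{theorem}

We derive the following estimate. With $\psi(x)=x$ in its conclusion, it
would be the bound behind the fractional form of the matching
conjecture. The negative term in $\psi$ supplies stability.

\begin{theorem}\label{thm:tail}
Let $k\ge2$ and $0<\theta<1$, and put
\[
 \delta=\theta/4000,\qquad\psi(x)=x-\delta x(1-x).
\]
Let $X_1,\ldots,X_k$ be independent and identically distributed, with
finitely many values in $[0,1]$. If
$\mu=\EE\psi(X_1)\le(1-\theta)/(k+1)$, then
\[
 \PP(X_1+\cdots+X_k\ge1)\le1-(1-\mu)^k.
\]
\end{theorem}
\begin{proof}
The case $\mu=0$ is trivial. Otherwise put $Y_i=\psi(X_i)/\mu-1$.
Let $G=E_0+\cdots+E_k$ and $D_i=E_i/G$. The vector $(D_0,\ldots,D_k)$ is
uniform on a $k$-dimensional simplex and is independent of $G$.
For $x\in[0,1]^k$ put $z_i=\psi(x_i)$ and
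\[
 Q(u)=\PP\Bigl(\sum_{i=1}^kz_iD_i\le u\Bigr).
\]
Then $K(z_1/\mu-1,\ldots,z_k/\mu-1)=Q(\mu)$. By Theorem~\ref{thm:VT}, it
suffices to prove
\begin{equation}\label{eq:Q-goal}
 Q(\mu)\le1-(1-\mu)^k\qquad\text{whenever }\textstyle\sum_ix_i\ge1.
\end{equation}
Since $\psi$ is increasing, decreasing an $x_i$ cannot decrease $Q(\mu)$.
We may therefore assume $\sum_ix_i=1$. Put
\[
 h=\sum_ix_i(1-x_i)=2\sum_{i<j}x_ix_j\le1,\qquad
 T=\sum_iz_i=1-\delta h.
\]
If $h=0$, then $z$ is a unit vector and equality holds
in~\eqref{eq:Q-goal}. Assume $h>0$, and define
\[
 \Lambda(v)=(k+1)\Bigl(1-\bigl(1-Q(\tfrac v{k+1})\bigr)^{1/k}\Bigr),
 \qquad0\le v\le T.
\]
With $\lambda=(k+1)\mu\le1-\theta<T$, our goal is $\Lambda(\lambda)\le\lambda$.

The quantity $1-Q(u)$ is the relative volume of a cap of the simplex.
By the Brunn--Minkowski inequality, its $k$th root is concave on
$[0,\max_iz_i]$. Thus $\Lambda$ is convex. Gr\"unbaum's
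inequality~\cite{Grunbaum} states that a half-space containing the
centroid of a $k$-dimensional convex body contains at least a fraction
$(k/(k+1))^k$ of its volume. The value of $\sum_iz_iD_i$ at the centroid
is $T/(k+1)$. Hence $\Lambda(T)\le1$, that is,
\begin{equation}\label{eq:right-end}
 \Lambda(T)-T\le\delta h.
\end{equation}

We next bound $\Lambda$ near zero. Since $z_i\ge x_i/2$, we have
$\sum_{i<j}z_iz_j\ge h/8$. For $r>0$, Markov's inequality gives
\[
 \PP\Bigl(\sum_iz_iE_i\le r\Bigr)
 \le e\,\EE\exp\Bigl(-\sum_i\frac{z_iE_i}r\Bigr)
 =e\prod_i\Bigl(1+\frac{z_i}r\Bigr)^{-1}\le\frac{8er^2}h.
\]
The event $G\le2(k+1)$ has probability at least $1/2$ and is independent
of the $D_i$. Taking $r=2v$, we obtain
$Q(v/(k+1))\le64ev^2/h\le200v^2/h$. For $0\le Q\le1/2$ we have
$(k+1)(1-(1-Q)^{1/k})\le4Q$. It follows that
\begin{equation}\label{eq:left-end}
 \Lambda(v)\le800v^2/h\le v/2\qquad\text{for }0\le v\le v_0:=h/1600.
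\end{equation}

If $\lambda\le v_0$, we are done. Otherwise $v_0<\lambda<T$. Convexity,
\eqref{eq:right-end} and \eqref{eq:left-end} give
\[
 (T-v_0)\bigl(\Lambda(\lambda)-\lambda\bigr)
 \le-(T-\lambda)\frac h{3200}+(\lambda-v_0)\delta h\le0,
\]
because $T-\lambda\ge\theta-\delta=3999\delta$ and $\lambda-v_0\le1$.
\end{proof}

\section{Families far from a cover}\label{sec:fractional}
In this section and the next, $k\ge2$ is arbitrary and $s\ge s_0$, where
$s_0$ is a sufficiently large absolute constant. Put
\begin{equation}\label{eq:parameters}
 \eps=s^{-1/25},\qquad L=s^{1/4},\qquad\delta=\eps/8000,\qquad
 n=\lceil(1+\eps)(k+1)s\rceil.
\end{equation}
All asymptotic notation refers to $s\to\infty$ and is uniform in $k$.
Since $(k+1)s\le n\le2(k+1)s$, we have
\begin{equation}\label{eq:basic}
 \frac13\le\frac{ks}n\le1,\qquad\Bigl(1-\frac sn\Bigr)^k\ge\frac1e.
\end{equation}
For $\F\subseteq\binom{[n]}k$, define
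\[
 \beta(\F)=|\F\setminus\Cov_k([s])|\Big/\binom nk.
\]

\begin{proposition}\label{prop:far}
Let $\F_0,\ldots,\F_s\subseteq\binom{[n]}k$ be shifted and
cross-dependent, with $|\F_j|\ge M(n,k,s)$ for all $j$. Then
\[
 \frac1{s+1}\sum_{j=0}^s\beta(\F_j)<\frac{460}{\delta L}.
\]
\end{proposition}

\subsection{Regular sets}
Call $A\in\binom{[n]}k$ \emph{regular} if
\begin{equation}\label{eq:regular}
 |A\cap[v]|\le\frac{Lv}s\quad(1\le v\le n),\qquad
 |A\cap[v]|\le\frac v{s+1}\quad(s^2\le v\le n).
\end{equation}

\begin{lemma}\label{lem:regular}
The fraction of $k$-sets that are not regular is at most $2/L$.
\end{lemma}
\begin{proof}
Choose $A$ uniformly. The ratios $|A\cap[v]|/v$, for
$v=n,n-1,\ldots,1$, form a martingale with mean $k/n\le1/s$. By Doob's
maximal inequality, the first condition fails with probability at most
$1/L$.

The mean of $|A\cap[v]|$ is at most $\mu=v/((1+\eps)s)$, and
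$v/(s+1)\ge(1+\eps/2)\mu$. By~\eqref{eq:upper}, the second condition
fails with probability at most
\[
 \sum_{v\ge s^2}\exp\Bigl(-\frac{\eps^2v}{24s}\Bigr)
 =O(s/\eps^2)\exp(-\eps^2s/24)\le\frac1L.\qedhere
\]
\end{proof}

\subsection{Fractional matchings}
\begin{lemma}\label{lem:fractional}
Let $\F\subseteq\binom{[n]}k$ be shifted, with $|\F|\ge M(n,k,s)$. There
is a random regular member $A$ of $\F$ such that
\[
 \PP(v\in A)\le\frac1s\Bigl(1-\frac{\delta\beta(\F)}{10}+\frac{44}L\Bigr)
 \qquad\text{for every }v\in[n].
\]
\end{lemma}
\begin{proof}
Let $\F'$ consist of the regular members of $\F$. Let $w:[n]\to[0,1]$
have the least total weight $\tau$ subject to $\sum_{v\in A}w(v)\ge1$ for
all $A\in\F'$. By linear programming duality, $\F'$ has a fractional
matching of size $\tau$. We bound $\tau$ from below.

Put $\mu_0=(s/n)(1-20/L)$. By~\eqref{eq:basic},
\[
 (1-\mu_0)^k-\Bigl(1-\frac sn\Bigr)^k
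 \ge\frac{ks}n\cdot\frac{20}L\Bigl(1-\frac sn\Bigr)^{k-1}\ge\frac2L.
\]
The density of $\F$ is at least $1-(1-s/n)^k$. By
Lemma~\ref{lem:regular}, that of $\F'$ is at least $1-(1-\mu_0)^k$.

Rank the vertices by nonincreasing weight, and draw the elements of a
uniform $k$-set one at a time. Given the earlier draws, the next element
has rank at most $r$ with probability at most $r/(n-k+1)$. We can thus
couple the draws with independent uniform elements of $[n-k+1]$, each
of which is at most the rank of the corresponding draw. Let
$X_1,\ldots,X_k$ be the weights at these independent ranks. Then
\[
 \PP(X_1+\cdots+X_k\ge1)\ge|\F'|\Big/\binom nk\ge1-(1-\mu_0)^k.
\]
Since $\mu_0\le(1-\eps/2)/(k+1)$, Theorem~\ref{thm:tail} with
$\theta=\eps/2$ rules out $\EE\psi(X_1)<\mu_0$. Put
$H=\sum_vw(v)(1-w(v))$. As $\psi\ge0$, we get
\[
 \tau-\delta H=\sum_v\psi(w(v))\ge(n-k+1)\mu_0\ge s(1-21/L).
\]
In other words,
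\begin{equation}\label{eq:Delta}
 \Delta:=\frac\tau s-1+\frac{21}L\ge\frac{\delta H}s\ge0.
\end{equation}

Let $W=\{v:w(v)>1/2\}$. Then $|W|\le\tau+2H$ and
$\sum_{v\notin W}w(v)\le2H$. A member of $\F'$ avoiding $W$ has weight at
least one outside $W$. By Markov's inequality, such members form a
fraction at most $2Hk/n\le2H/s$ of all $k$-sets. Therefore the members of
$\F$ avoiding $W$ form a fraction at most $2H/s+2/L$. By shiftedness, no
more members avoid $[|W|]$ than avoid $W$. If $|W|>s$, the fraction of $k$-sets
meeting $[|W|]\setminus[s]$ is at most $(|W|-s)/s\le\Delta+2H/s$.
In either case, \eqref{eq:Delta} yields
\[
 \beta(\F)\le\frac{4H}s+\Delta+\frac2L\le\frac{5\Delta}\delta+\frac2L.
\]
Hence $\tau\ge s(1+\delta\beta(\F)/5-22/L)$. Normalizing an optimal
fractional matching gives a random $A\in\F'$ with $\PP(v\in A)\le1/\tau$.
Finally, use $(1+a-b)^{-1}\le1-a/2+2b$ for $0\le a\le1$ and
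$0\le b\le1/2$.
\end{proof}

\subsection{Rounding}
\begin{proof}[Proof of Proposition~\ref{prop:far}]
Suppose that the average of the $\beta(\F_j)$ is at least
$460/(\delta L)$. Choose $A_j\in\F_j$ independently by
Lemma~\ref{lem:fractional}, and put $N_v=\sum_j|A_j\cap[v]|$. Then
\[
 \EE N_v\le v\Bigl(1+\frac1s\Bigr)\Bigl(1-\frac2L\Bigr)
 \le v\Bigl(1-\frac1L\Bigr).
\]
By regularity, each summand lies in $[0,Lv/s]$. Apply~\eqref{eq:upper} to
$sN_v/(Lv)$, with $\mu=(1-1/L)s/L$ and $\xi=1/L$. This gives
\[
 \PP(N_v>v)\le\exp\bigl(-s/(4L^3)\bigr)=e^{-L/4}.
\]
Since $s^2e^{-L/4}<1$, some choice has $N_v\le v$ for all $v<s^2$. For
$v\ge s^2$, the inequality $N_v\le v$ follows from the second condition
in~\eqref{eq:regular}. Lemma~\ref{lem:prefix} now gives a rainbow
matching, a contradiction.
\end{proof}

\section{Families close to a cover}\label{sec:links}
We keep the parameters~\eqref{eq:parameters} and prove the exact result
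for shifted families.

\begin{proposition}\label{prop:shifted}
Let $\F_0,\ldots,\F_s\subseteq\binom{[n]}k$ be shifted and
cross-dependent, with $|\F_j|\ge M(n,k,s)$ for all $j$. Then
$\F_0=\cdots=\F_s=\Cov_k([s])$.
\end{proposition}

Put
\[
 V=[n]\setminus[s+1],\qquad N=|V|,\qquad m=\lfloor\eps s/4\rfloor,\qquad
 y=\lfloor m^2/(12s)\rfloor.
\]
Then $(1+\eps)ks\le N\le6(k-1)s$ and $y\le m$. Also $y=\Theta(\eps^2s)$.

\subsection{Links and free families}
Let $\F$ be shifted, with $|\F|\ge M(n,k,s)$. For $0\le j\le s$, define
the \emph{$j$th link} and its density by
\[
 \F^{(j)}=\{B\in\tbinom V{k-1}:B\cup\{s+1-j\}\in\F\},\qquad
 a_j(\F)=|\F^{(j)}|\Big/\binom N{k-1}.
\]
The links are shifted on $V$, and $a_0(\F)\le\cdots\le a_s(\F)$. Put
\[
 D(\F)=|\F\setminus\Cov_k([s])|\Big/\binom N{k-1}.
\]
We call $\F$ \emph{free} if it contains the progression
$Z=\{s+1+im:i\in[k]\}\subseteq V$.

\begin{lemma}\label{lem:links}
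We have $D(\F)\le9s\beta(\F)$ and
\begin{equation}\label{eq:deficiency}
 1-a_j(\F)\le D(\F)/j\qquad(1\le j\le s).
\end{equation}
If $\F$ is not free, then $D(\F)\le m\,a_0(\F)$, and
$a_j(\F)\ge j/(j+m)$ for $1\le j\le s$.
\end{lemma}
\begin{proof}
Since $n-k+1\ge ks$, we have
$\binom N{k-1}/\binom{n-1}{k-1}\ge(1-1/k)^{k-1}\ge1/e$. Together with
$n/k\le3s$, this gives $\binom nk\le9s\binom N{k-1}$ and the first
assertion.

The size assumption means that
$|\Cov_k([s])\setminus\F|\le|\F\setminus\Cov_k([s])|$. Count only the
missing sets whose trace on $[s+1]$ is a single point of $[s]$. This gives
$\sum_{j=1}^s(1-a_j(\F))\le D(\F)$, and monotonicity
yields~\eqref{eq:deficiency}.

Let $\mathcal H=\F\cap\binom Vk$. Shiftedness gives
$\partial\mathcal H\subseteq\F^{(0)}$. If $\F$ is not free,
Lemma~\ref{lem:shadow}, applied on $V$, shows that
\[
 |\F\setminus\Cov_k([s])|=|\F^{(0)}|+|\mathcal H|\le m|\F^{(0)}|.
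\]
Thus $D(\F)\le m\,a_0(\F)\le m\,a_j(\F)$. Substituting
in~\eqref{eq:deficiency} proves the last assertion.
\end{proof}

\subsection{The reserve and the remaining blocks}
Take $s+4m$ random blocks in $V$; this is possible since
$(s+4m)(k-1)\le N$. The union of the first $m$ blocks is the
\emph{reserve} $Y$. The other $t=s+3m$ blocks are \emph{ordinary}.

\begin{lemma}\label{lem:reserve}
With probability $1-o(1)$, the reserve contains $y$ disjoint $k$-sets
$A\preceq Z$.
\end{lemma}
\begin{proof}
For $i\in[k]$, let $V_i$ consist of the first $im$ points of $V$. The
variable $|Y\cap V_i|$ is hypergeometric, with mean
$im^2(k-1)/N\ge2iy$. By~\eqref{eq:lower}, we have $|Y\cap V_i|\ge iy$ for
all $i$, except with probability at most $\sum_{i\ge1}e^{-iy/4}=o(1)$.
In that event, list $Y$ as $u_1<u_2<\cdots$. The sets
$\{u_r,u_{y+r},\ldots,u_{(k-1)y+r}\}$, $r\in[y]$, are as required.
\end{proof}

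\begin{lemma}\label{lem:hall}
Let $J\subseteq[s]$. For $j\in J$, let $\G_j\subseteq\binom V{k-1}$ be
shifted, with density at least $j/(j+m)$, and let $X_j$ count the ordinary
blocks in $\G_j$. Then $\sum_{j\in J}\PP(X_j\le j)=o(1)$.
\end{lemma}
\begin{proof}
We have $\EE X_j\ge\mu_j:=tj/(j+m)$, and we use Lemma~\ref{lem:blocks}.
For $j\le m$, we have $\mu_j\ge2j/\eps$, so
$\PP(X_j\le j)\le e^{-j/(4\eps)}$. For $m<j\le s$, we have $\mu_j\ge s/2$ and
\[
 \frac j{\mu_j}\le\frac{s+m}{s+3m}\le1-\frac ms,
\]
so $\PP(X_j\le j)\le e^{-m^2/(4s)}$. The sum of these bounds is $o(1)$.
\end{proof}

\subsection{The shifted case}
\begin{proof}[Proof of Proposition~\ref{prop:shifted}]
Proposition~\ref{prop:far} and Lemma~\ref{lem:links} give
\begin{equation}\label{eq:total}
 \sum_{i=0}^sD(\F_i)=O\Bigl(\frac{s^2}{\eps L}\Bigr)\le\frac{y^2}2,
\end{equation}
since $y^2=\Theta(\eps^4s^2)$ and $\eps^5L=s^{1/20}$.

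We will give some of the families distinct \emph{ranks}
$j\in\{0,\ldots,s\}$. Let $\G_j$ be the $j$th link of the family of rank
$j$, and let $X_j$ count the ordinary blocks in $\G_j$. Suppose that
$X_j\ge j+1$ for every rank in use. Going through the ranks in increasing
order, we can then choose distinct ordinary blocks $B_j\in\G_j$. The sets
$B_j\cup\{s+1-j\}$ form a rainbow matching of the ranked families, and they
avoid the reserve.

\emph{Case 1: some family is free.}
Let $r\ge1$ be the smaller of $y$ and the number of free families. Set
aside $r$ free families with the largest values of $D$. Give the other
families the ranks $r,\ldots,s$ in any order.

We claim that each $\G_j$ has density at least $j/(j+m)$. For a family
that is not free, this is Lemma~\ref{lem:links}. If a free family $\F$ has
rank $j$, then $r=y\le j$, and~\eqref{eq:total} gives $D(\F)\le y/2$. Since
$y\le\min\{j,m\}$, inequality~\eqref{eq:deficiency} yields
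\[
 1-a_j(\F)\le\frac y{2j}\le\frac m{j+m},
\]
as claimed.

By Lemmas~\ref{lem:reserve} and~\ref{lem:hall}, some outcome has
$X_j\ge j+1$ for $r\le j\le s$ and has $r$ disjoint sets $A\preceq Z$ in the
reserve. These sets belong to every free family. Assigning them to the
families set aside completes a rainbow matching, a contradiction.

\emph{Case 2: no family is free.}
Put $\alpha=\max_ia_0(\F_i)$, and suppose that $\alpha>0$. Give rank $0$
to a family attaining this maximum, and give the others the ranks
$1,\ldots,s$. We obtain a contradiction once we show that
\begin{equation}\label{eq:compare}
 \sum_{j=1}^s\PP(X_j\le j)<\PP(X_0\ge1).
\end{equation}
If $\alpha\ge1/s$, the right side is at least $1-(1-\alpha)^t\ge1-1/e$ by
Lemma~\ref{lem:blocks}. The left side is $o(1)$ by Lemmas~\ref{lem:links}
and~\ref{lem:hall}.

Suppose that $\alpha<1/s$. For $j\ge1$, Lemma~\ref{lem:links} shows that
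$\G_j$ has density at least $1-m\alpha$. If $X_j\le j$, at least $3m$
ordinary blocks lie outside $\G_j$. Lemma~\ref{lem:blocks} gives
\[
 \PP(X_j\le j)\le\binom t{3m}(m\alpha)^{3m}
 \le\Bigl(\frac{et\alpha}3\Bigr)^{3m}\le(0.95s\alpha)^{3m}
 \le0.95^{3m}s\alpha.
\]
The left side of~\eqref{eq:compare} is thus at most
$0.95^{3m}s^2\alpha<\alpha$. The right side is at least $\alpha$, the
probability that the first ordinary block lies in $\G_0$.

Hence $\alpha=0$, and Lemma~\ref{lem:links} gives $D(\F_i)=0$ for all $i$.
Every $\F_i$ is contained in $\Cov_k([s])$, and its size forces equality.
\end{proof}

\section{Equality cases and proof of the main theorem}\label{sec:equality}

\subsection{Reversing a shift}
As in~\cite[Section~5.2]{WZ}, the possible inverse shifts are determined by
a connectivity argument.

\begin{lemma}\label{lem:inverse}
Let $k\ge2$, $s\ge2$ and $n\ge k(s+1)$. Let
$\F_0,\ldots,\F_s\subseteq\binom{[n]}k$ be cross-dependent, and suppose that
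$S_{uv}(\F_j)=\Cov_k(X)$ for all $j$, where $|X|=s$. Then there is an
$s$-set $X'$ with $\F_j=\Cov_k(X')$ for all $j$.
\end{lemma}
\begin{proof}
If $X$ contains both or neither of $u,v$, then $\Cov_k(X)$ contains both or
neither member of each pair $\{P+u,P+v\}$. In this case the shift changed
nothing. If $v\in X$ and $u\notin X$, then $\Cov_k(X)$ is not fixed by
$S_{uv}$ and cannot be an image of it.

Let $u\in X$ and $v\notin X$. Each $\F_j$ contains all $k$-sets meeting
$X-u$. For every $(k-1)$-set $P$ avoiding $X+v$, it contains exactly one of
$P+u$ and $P+v$. Let $c_j(P)\in\{u,v\}$ record this choice. On all other
sets $\F_j$ agrees with $\Cov_k(X)$.

Suppose that $i\ne j$, $P\cap P'=\varnothing$ and $c_i(P)\ne c_j(P')$. Then
$P+c_i(P)$ and $P'+c_j(P')$ are disjoint. Since $n\ge k(s+1)$, they extend
to a rainbow matching in which each remaining set uses one point of
$X-u$. This is impossible. Now $n-s-1\ge3(k-1)$, so any two of the sets $P$
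are disjoint from a common third one. It follows that all the functions
$c_j$ are equal to one constant $c$. Take $X'=X-u+c$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C=\max\{1,C_0s_0\}$, with $C_0$ from Theorem~\ref{thm:KLLM} and $s_0$
from Section~\ref{sec:fractional}. First suppose that every $k_j$ equals
$k$. If $s<s_0$, then $n\ge C_0(s+1)k$ and Theorem~\ref{thm:KLLM} applies.

Let $s\ge s_0$, and put $n_0=\lceil(k+1)(s+s^{24/25})\rceil\le n$. Apply
simultaneous shifts until every family is shifted. By
Lemma~\ref{lem:restriction}(ii), the restrictions to $[n_0]$ have at least
$M(n_0,k,s)$ members each. They are shifted and cross-dependent, so
Proposition~\ref{prop:shifted} shows that none contains
$\{s+1,\ldots,s+k\}$. Consequently no shifted family has a member avoiding
$[s]$, and all of them equal $\Cov_k([s])$. Applying
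Lemma~\ref{lem:inverse} to the shifts in reverse order gives the assertion
for the original families.

For general $k_j$, let $\F_j^+$ consist of the $k$-sets containing a member
of $\F_j$. These families are cross-dependent, and each has at least
$M(n,k,s)$ members by Lemma~\ref{lem:restriction}(i). Hence they all equal
$\Cov_k(X)$ for one $s$-set $X$. A member of $\F_j$ avoiding $X$ would extend
to a $k$-set avoiding $X$. Thus $\F_j\subseteq\Cov_{k_j}(X)$, and equality
follows from the size assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
By continuity, we may assume that the inequality for $p$ is strict. For
large $n'$, put $k=\lfloor pn'\rfloor$. The families
$\{A\in\binom{[n']}k:A\cap[n]\in\F_j\}$ are cross-dependent, and
Theorem~\ref{thm:main} applies to them. As $n'\to\infty$, their densities
tend to $\mu_p(\F_j)$, while $M(n',k,s)/\binom{n'}k$ tends to $1-(1-p)^s$.
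\end{proof}

\appendix
\section{The inequality of Vlassis and Thomas}\label{sec:appendix}
The following proof of Theorem~\ref{thm:VT} uses the method of random
chains from~\cite{VT}.

The letters $E,E'$ denote exponential variables of mean one, independent
of each other and of the other terms in an expression. Call $Z$
\emph{admissible} if it is a nonempty sum of nonzero multiples of
independent exponential variables. Its density is log-concave. The density
is continuous if there are at least two terms, and is positive everywhere if
both signs occur. Let $f[Z]$ denote its value at zero. For admissible $Z$
and $b,c>0$, conditioning on $Z$ gives
\begin{align}
 \PP(Z-cE\le0)-\PP(Z\le0)&=c\,f[Z-cE],\label{eq:one}\\
 \PP(Z-cE\le0)-\PP(Z+bE\le0)&=(b+c)\,f[Z+bE-cE'].\label{eq:two}
\end{align}
For the second identity, note that $bE-cE'$ has density $e^{-x/b}/(b+c)$
for $x>0$ and $e^{x/c}/(b+c)$ for $x<0$. Fix $b>0$. If both signs occur in
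$Z$, put $R(Z)=f[Z+bE']/f[Z]$.

\begin{lemma}\label{lem:ratio}
Let $W$ be admissible and let $u\le v$ be nonzero. Suppose that both signs
occur in each of $W+uE$ and $W+vE$. Then $R(W+uE)\ge R(W+vE)$.
\end{lemma}
\begin{proof}
Let $g$ be the density of $W+uE+vE'$. It is log-concave, positive and
continuously differentiable. The densities of $W+uE$ and $W+vE$ are
$g_u=g+vg'$ and $g_v=g+ug'$, respectively. For $x>0$,
\[
 g_u(-x)g_v(0)-g_v(-x)g_u(0)
 =(v-u)\bigl(g'(-x)g(0)-g(-x)g'(0)\bigr)\ge0,
\]
since $g'/g$ is nonincreasing. Integrate against $b^{-1}e^{-x/b}$ and
divide by $g_u(0)g_v(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:VT}]
A finitely supported law of mean zero is a mixture of two-point laws of
mean zero and the point mass at zero. Condition on the components, and
discard the variables that vanish. If none remains, then $K=1$ and the
assertion is trivial. We may thus assume that $Y_i\in\{-c_i,b_i\}$, where
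\[
 b_i>0,\qquad1\ge c_1\ge\cdots\ge c_k>0,\qquad
 \PP(Y_i=b_i)=\frac{c_i}{b_i+c_i}.
\]
Let $\pi_m$ be the law of the set $\{i\le m:Y_i=b_i\}$. For $S\subseteq[m]$, put
\[
 Z(S)=\sum_{i\in S}b_iE_i-\sum_{i\in[m]\setminus S}c_iE_i-E_0,\qquad
 \kappa_m(S)=\PP(Z(S)\le0).
\]
For a maximal chain $\mathcal S$ in $2^{[m]}$ and an upset $\U$, let
$\kappa_m(\mathcal S,\U)$ be the value of $\kappa_m$ at the smallest member of
$\mathcal S\cap\U$, or zero if there is none.

We prove by induction on $m$ that there is a random maximal chain with
\begin{equation}\label{eq:chain}
 \pi_m(\U)\le\EE\,\kappa_m(\mathcal S,\U)\qquad
 \text{for every upset }\U\subseteq2^{[m]}.
\end{equation}
The theorem follows on taking $m=k$ and $\U=\{S:\kappa_k(S)\le\alpha\}$.
For $m=1$, we have $\kappa_1(\varnothing)=1$ and
$\kappa_1(\{1\})=1/(1+b_1)\ge c_1/(b_1+c_1)$, as required.

For the induction step, write $b=b_{m+1}$, $c=c_{m+1}$ and $p=c/(b+c)$.
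Fix a maximal chain $S_0\subset\cdots\subset S_m$. Put $Z_j=Z(S_j)$ for
$j\le m$, and $Z_{m+1}=\sum_{i\le m}b_iE_i+E_0$. For $0\le j\le m$, we obtain
$Z_{j+1}$ from $Z_j$ by changing one coefficient $-c'$ into a positive
coefficient $b'$, where $c'\ge c$. For $0\le j\le m+1$, define
\[
 A_j=\PP(Z_j-cE\le0),\quad K_j=\PP(Z_j\le0),\quad B_j=\PP(Z_j+bE\le0),\quad
 \theta_j=\frac{K_j-B_j}{A_j-B_j}.
\]
Then $K_{m+1}=B_{m+1}=0$, $\theta_0=1$ and $\theta_{m+1}=0$. By
\eqref{eq:one} and \eqref{eq:two},
\[
 1-\theta_j=\frac p{R(Z_j-cE)}\qquad(1\le j\le m+1).
\]
Lemma~\ref{lem:ratio}, with $u=-c'$ and $v=b'$, shows that $\theta_j$ is
nonincreasing. Applying~\eqref{eq:two} to the coefficient that changes gives
\[
 K_j-K_{j+1}=(b'+c')f[Z_{j+1}-c'E],\qquad
 B_j-B_{j+1}=(K_j-K_{j+1})\,R(Z_{j+1}-c'E).
\]
Lemma~\ref{lem:ratio}, with $u=-c'$ and $v=-c$, therefore yields
\begin{equation}\label{eq:transfer}
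 (1-\theta_{j+1})(B_j-B_{j+1})\ge p(K_j-K_{j+1})\qquad(0\le j\le m).
\end{equation}

Choose $J\in\{0,\ldots,m\}$ with $\PP(J\ge j)=\theta_j$, and form the chain
\[
 \mathcal S':\quad S_0\subset\cdots\subset S_J\subset S_J\cup\{m+1\}
 \subset\cdots\subset S_m\cup\{m+1\}.
\]
Let $\U\subseteq2^{[m+1]}$ be an upset. Its sections
$\U_0=\{S\subseteq[m]:S\in\U\}$ and
$\U_1=\{S\subseteq[m]:S\cup\{m+1\}\in\U\}$ are upsets, and
$\U_0\subseteq\U_1$. Let $j_i$ be the least $j$ with $S_j\in\U_i$, or $m+1$ if
there is none. Then $j_1\le j_0$. The value $\kappa_{m+1}(\mathcal S',\U)$ is
$A_{j_0}$ if $J\ge j_0$, and is $B_{\max\{J,j_1\}}$ otherwise. Taking the
expectation over $J$ and using~\eqref{eq:transfer}, we get
\begin{align*}
 \EE\,\kappa_{m+1}(\mathcal S',\U)
 &=\theta_{j_0}A_{j_0}+(1-\theta_{j_0})B_{j_0}
   +\sum_{j=j_1}^{j_0-1}(1-\theta_{j+1})(B_j-B_{j+1})\\
 &\ge K_{j_0}+p(K_{j_1}-K_{j_0})
 =(1-p)\kappa_m(\mathcal S,\U_0)+p\,\kappa_m(\mathcal S,\U_1).
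\end{align*}
Now average over the random chain $\mathcal S$ given by the induction
hypothesis. The last expression has mean at least
$(1-p)\pi_m(\U_0)+p\pi_m(\U_1)=\pi_{m+1}(\U)$. This
proves~\eqref{eq:chain} for $m+1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH} R. Aharoni and D. Howard, Size conditions for the existence of
rainbow matchings, manuscript.
\bibitem{AFHRRS} N. Alon, P. Frankl, H. Huang, V. R\"odl, A. Ruci\'nski and
B. Sudakov, Large matchings in uniform hypergraphs and the conjectures of
Erd\H{o}s and Samuels, J. Combin. Theory Ser. A 119 (2012), 1200--1215.
\bibitem{BDE} B. Bollob\'as, D. E. Daykin and P. Erd\H{o}s, Sets of independent
edges of a hypergraph, Quart. J. Math. Oxford 27 (1976), 25--32.
\bibitem{CLZ} M. Cao, H. Liu and H. Zhang, A near-optimal linear range for the
Erd\H{o}s Matching Conjecture, preprint (2026).
\bibitem{DR} D. Dubhashi and D. Ranjan, Balls and bins: a study in negative
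dependence, Random Structures Algorithms 13 (1998), 99--124.
\bibitem{Erdos} P. Erd\H{o}s, A problem on independent $r$-tuples, Ann. Univ.
Sci. Budapest. E\"otv\"os Sect. Math. 8 (1965), 93--95.
\bibitem{EKR} P. Erd\H{o}s, C. Ko and R. Rado, Intersection theorems for
systems of finite sets, Quart. J. Math. Oxford 12 (1961), 313--320.
\bibitem{Feige} U. Feige, On sums of independent random variables with
unbounded variance and estimating the average degree in a graph, SIAM J.
Comput. 35 (2006), 964--984.
\bibitem{F91} P. Frankl, Shadows and shifting, Graphs Combin. 7 (1991), 23--29.
\bibitem{F13} P. Frankl, Improved bounds for Erd\H{o}s' Matching Conjecture,
J. Combin. Theory Ser. A 120 (2013), 1068--1072.
\bibitem{FK} P. Frankl and A. Kupavskii, The Erd\H{o}s Matching Conjecture and
concentration inequalities, J. Combin. Theory Ser. B 157 (2022), 366--400.
\bibitem{Fu} W. Fu et al., Sharp small-deviation inequalities for sums of
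independent nonnegative random variables, preprint (2026).
\bibitem{Gaffke} N. Gaffke, Three test statistics for a nonparametric one-sided
hypothesis on the mean of a nonnegative variable, Math. Methods Statist. 14
(2005), 451--467.
\bibitem{Grunbaum} B. Gr\"unbaum, Partitions of mass-distributions and of
convex bodies by hyperplanes, Pacific J. Math. 10 (1960), 1257--1261.
\bibitem{HLS} H. Huang, P.-S. Loh and B. Sudakov, The size of a hypergraph and
its matching number, Combin. Probab. Comput. 21 (2012), 442--450.
\bibitem{JP} K. Joag-Dev and F. Proschan, Negative association of random
variables with applications, Ann. Statist. 11 (1983), 286--295.
\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Tur\'an problems
for expanded hypergraphs, Combinatorica 45 (2025); see also Global
hypercontractivity and its applications, arXiv:2103.04604.
\bibitem{Kup} A. Kupavskii, Rainbow version of the Erd\H{o}s Matching
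Conjecture via concentration, Comb. Theory 3 (2023).
\bibitem{Lovasz} L. Lov\'asz, Combinatorial Problems and Exercises,
North-Holland, 1979, Problem 13.31.
\bibitem{LWY} H. Lu, Y. Wang and X. Yu, A better bound on the size of rainbow
matchings, J. Combin. Theory Ser. A 195 (2023), 105700.
\bibitem{NW} Z. Nie and J. Wei, On Feige's conjecture, preprint (2026).
\bibitem{Pyber} L. Pyber, A new generalization of the Erd\H{o}s--Ko--Rado
theorem, J. Combin. Theory Ser. A 43 (1986), 85--90.
\bibitem{TT} H. Tanaka and N. Tokushige, A semidefinite programming approach to
cross $2$-intersecting families, preprint (2025).
\bibitem{VT} N. Vlassis and P. S. Thomas, An exact distribution-free test for
means of nonnegative random variables, preprint (2026).
\bibitem{WZ} B. Wu and H. Zhang, The maximum product of nontrivial cross
$t$-intersecting families, arXiv:2611.15327.
\bibitem{ZW} H. Zhang and B. Wu, On a conjecture of Tokushige for
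cross-$t$-intersecting families, J. Combin. Theory Ser. B 171 (2025), 49--70.
\end{thebibliography}
\end{document}
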